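\documentclass[letterpaper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\1{{\bf 1}}
\def\e{\mathbf{e}}
\def\d{\mathrm{d}}
\def\HH{\mathcal{H}}
\def\MA{\mathrm{M}}
\def\mm{\mathfrak{m}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title[The Singular Set of Monotone Measure-preserving Maps]{Finite Measure and Rectifiability of the Singular Set of Monotone Measure-preserving Maps}
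\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quadratic cost optimal transport between continuous positive densities, with an arbitrary smooth planar domain as its target, has a singular set of locally finite length. The total length is finite if the source is convex. Almost every singular point is a discontinuity point, so the singular set is rectifiable. The same holds in every dimension for targets that are locally convex or concave, such as convex domains with smooth convex holes. We also show that optimal transports onto $C^{1,1}$ domains are $SBV$ in every dimension.
\end{abstract}
\maketitle

\section{Introduction}

On the real line, the monotone map between two positive densities, each living on finitely many intervals, is easy to describe. It jumps across the gaps of the target and is continuous elsewhere. So it has finitely many singular points, and all of them are jumps. This paper concerns the analogue of that statement in $\R^n$.

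Let $f$ and $g$ be probability densities, bounded away from zero and infinity on bounded open sets $X$ and $Y$. By the theorems of Brenier \cite{B} and McCann \cite{M}, exactly one gradient $\nabla u$ of a convex function pushes $f$ forward to $g$. Caffarelli \cite{C1} proved that $\nabla u$ is continuous and injective if $Y$ is convex. Figalli and Jhaveri \cite{FJ} extended this to all convex targets, bounded or not, and to locally doubling measures. As they recall, the convexity of $Y$ cannot be dispensed with.

For non-convex targets, Figalli \cite{F1} in the plane and Figalli and Kim \cite{FK} in general showed that $\nabla u$ is regular outside a relatively closed set of Lebesgue measure zero (see \cite{DF3} for other costs). The problem of estimating this singular set was raised in \cite{DF2}. It is expected to have the same structure as the set where a convex function is not differentiable, and so to be $(n-1)$-rectifiable (see \cite[Section 4]{G}). For smooth planar domains, Mooney and Rakshit conjectured that it has finite length \cite[Section 5]{MoR}. Convexity places the discontinuities of $\nabla u$ on countably many Lipschitz hypersurfaces, but it controls neither their total area nor their closure.

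Precise answers are known for targets made of separated pieces \cite{KM,CL} and for polygonal targets \cite{CLL}. For polygons, McCann and Rakshit \cite{McR} have bounded the total length. For general smooth domains, the best result is the recent theorem of Chen, Li, Li, Liu, and Wu \cite{CLLLW}: the singular set has Hausdorff dimension at most $n-1$. A dimension bound leaves open whether the set is rectifiable, and whether its $(n-1)$-dimensional measure is finite or even $\sigma$-finite. These are the questions we address.

\subsection{Results}
Throughout, $n\ge2$, the sets $X,Y\subset\R^n$ are bounded and open, and $u:\R^n\to\R$ is a Lipschitz convex function with $(\nabla u)_\# f=g$.

\begin{definition}
The {\it singular set} and the {\it jump set} of $\nabla u$ are
\[
\Sigma:=\{x\in X:\partial u(x)\cap\partial Y\ne\emptyset\}\quad\text{and}\quad J:=\{x\in X:\diam\partial u(x)>0\}.
\]
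\end{definition}

The set $\Sigma$ is relatively closed. By \cite{FK}, it contains $J$, and near each point of $X\setminus\Sigma$ the potential $u$ is a strictly convex $C^{1,\alpha}$ Alexandrov solution of $\det D^2u=f/g(\nabla u)$. For smooth densities, $\Sigma$ is exactly the set where $\nabla u$ fails to be a local diffeomorphism (see \cite[Lemma 2.1]{CLLLW}).

Our main theorem covers every smooth target in the plane.

\begin{theorem}\label{thm: plane}
Let $n=2$, let $Y$ have $C^\infty$ boundary, and let $f$ and $g$ be continuous and positive on $\overline X$ and $\overline Y$. Then
\[
\HH^1(\Sigma\cap K)<\infty\quad\text{for every compact }K\subset X,\qquad\text{and}\qquad\HH^1(\Sigma\setminus J)=0.
\]
In particular, $\Sigma$ is rectifiable. If $X$ is convex, then $\HH^1(\Sigma)<\infty$.
\end{theorem}

We say that $Y$ is {\it convex at} $y\in\partial Y$ if $Y\cap B_r(y)$ is convex for some $r>0$. We say that it is {\it concave at} $y$ if, near $y$ and after a rotation, it is the region above the graph of a concave $C^\infty$ function. The curvatures are allowed to vanish.

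\begin{theorem}\label{thm: all n}
Let $n\ge2$, let $Y$ be convex or concave at each of its boundary points, and let $f$ and $g$ be continuous and positive on $\overline X$ and $\overline Y$. Then
\[
\HH^{n-1}(\Sigma\cap K)<\infty\quad\text{for every compact }K\subset X,\qquad\text{and}\qquad\HH^{n-1}(\Sigma\setminus J)=0.
\]
In particular, $\Sigma$ is $(n-1)$-rectifiable. If $X$ is convex, then $\HH^{n-1}(\Sigma)<\infty$.
\end{theorem}

Our last theorem needs neither a sign on the curvature nor continuous densities.

\begin{theorem}\label{thm: SBV}
Let $n\ge2$, let $Y$ have $C^{1,1}$ boundary, and let $f$ and $g$ be bounded away from zero and infinity on $X$ and $Y$. Then $\nabla u\in SBV(X;\R^n)$, that is, $D^2u$ has no Cantor part in $X$.
\end{theorem}

\begin{remark}
The exponent $n-1$ is optimal: if $X$ is a ball and $Y$ is a union of two balls with disjoint closures, then $\Sigma$ disconnects $X$. Some assumption on $\partial Y$ is also needed. Take the uniform density on the unit cube and $u=\frac12|x|^2+k(x_1)$. If $k'$ is an increasing step function whose jumps accumulate at $\frac12$, then $J$ does not have locally finite measure. If $k'$ is the Cantor function, then $\nabla u\notin SBV$. In both cases the target density is uniform on an open set.
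\end{remark}

\begin{remark}
Theorem~\ref{thm: plane} proves the conjecture of Mooney and Rakshit for convex sources, and its interior form for all sources. We do not exclude that infinite length accumulates at the boundary of a non-convex source. For $n\ge3$, Theorem~\ref{thm: all n} does not cover boundaries with saddle points.
\end{remark}

\subsection{Structure}
In Section~\ref{sec: all n}, we prove Theorem~\ref{thm: all n}. We follow the sections of the dual potential at a point of $\partial Y$ and stop at the first height at which $\partial Y$ looks flat in them. Flatness then persists and forces a jump as large as the section. Before the stopping time, $\partial Y$ cannot become steep in the section, and this lets us sum over the stopped sections with no loss. The points that never stop are handled by a rigidity argument.

Several tools come from earlier work. The dual localization, the polynomial blow-ups of $\partial Y$, and the comparison of the covering cost of a section with a finite measure all appear in \cite{CLLLW}. Lemma~\ref{lem: half space} rests on the monotonicity formula of Collins and Tong \cite{CT}, of which we reprove the case we need. Pogorelov's estimate in a direction of invariance is used as in \cite{C2}, and sections at concave boundary points were studied in \cite{AC,MoR}. Our volume arguments with cones are relatives of the mass balance arguments of \cite{C1,FK,FJ}.

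Section~\ref{sec: plane} completes the proof of Theorem~\ref{thm: plane} by treating inflection points and points where the curvature vanishes to infinite order. Section~\ref{sec: SBV} contains the short, independent proof of Theorem~\ref{thm: SBV}.

\section{Proof of Theorem~\ref{thm: all n}}\label{sec: all n}

We write $|A|$ for Lebesgue measure, $A^\circ$ for the polar body, and $\MA w$ for the Monge--Amp\`ere measure of $w$, which we identify with its density when it has one. We use freely the basic theory of Alexandrov solutions in \cite{F2}, together with the following three facts.

First, if $w$ is convex and $\Lambda$-Lipschitz on $\R^n$, then (see \cite{AAC})
\begin{equation}\label{eqn: jumps}
\HH^{n-1}(\{x\in B_R:\diam\partial w(x)\ge\delta\})\le C(n,\Lambda,R,\delta).
\end{equation}
Second, if $\MA w\ge\lambda$ in the interior of a convex set $A$ on which $w$ oscillates by at most $h$, then (see \cite[Lemma 2.2]{Mo})
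\begin{equation}\label{eqn: volume}
|A|\le C(n,\lambda)h^{n/2}.
\end{equation}
Third, if $A\subset\{|\xi\cdot z|\le1\}$ is convex and $\xi\cdot\bar z=t>1$, then the cone from $\bar z$ over the largest slice of $A$ orthogonal to $\xi$ shows that
\begin{equation}\label{eqn: cone}
|\conv(A\cup\{\bar z\})|\ge\frac{t-1}{2n}|A|.
\end{equation}
We also recall that, for $x\in X$, the extreme points of $\partial u(x)$ lie in $\overline Y$, and that $\partial u(x)\cap Y=\emptyset$ if $x\in J$ (see \cite{FK}).

Let $\mathcal G:=\{(x,y)\in X\times\partial Y:y\in\partial u(x)\}$. Call a subset of $X$ {\it tame} if it has finite $\HH^{n-1}$ measure and lies in $J$ up to an $\HH^{n-1}$-null set. Call a pair $(\bar x,\bar y)\in\overline{\mathcal G}$ {\it good} if it has a neighborhood whose intersection with $\mathcal G$ projects onto a tame set. By compactness, Theorems~\ref{thm: plane} and \ref{thm: all n} follow if $(\bar x,\bar y)$ is good whenever $\bar x\in X$ or $X$ is convex. We fix such a pair.

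\subsection*{Part 1: Convex boundary points}

\begin{lemma}\label{lem: convex}
Suppose $Y\cap B_{3\delta}(\bar y)$ is convex. If $(x,y)\in\mathcal G$ and $y\in B_\delta(\bar y)$, then $\diam\partial u(x)\ge\delta$. In particular, $(\bar x,\bar y)$ is good.
\end{lemma}

\begin{proof}
Otherwise, $x$ lies in the open set $X':=\{x'\in X:\partial u(x')\subset B_{3\delta}(\bar y)\}$. The map $\nabla u$ sends $f\1_{X'}$ to the restriction of $g$ to the convex set $Y':=Y\cap B_{3\delta}(\bar y)$. By \cite{C1}, $u$ is $C^1$ and strictly convex in $X'$. So $\nabla u(X')$ is an open subset of $\overline{Y'}$, hence of $Y'$, contradicting $y\in\partial Y$. The last assertion follows from \eqref{eqn: jumps}.
\end{proof}

\subsection*{Part 2: Symmetric sections}
For a convex function $w:\R^n\to\R$ whose graph contains no line, set
\[
E_h(y)=E^w_h(y):=\{e\in\R^n:w(y+e)+w(y-e)-2w(y)\le h\}.
\]
This is a symmetric convex body, continuous in $(y,h)$, and $E_h\subset E_{th}\subset tE_h$ for $t\ge1$. We call $w$ {\it admissible} if, in addition, $\MA w\le\Lambda$ on $\R^n$ for some $\Lambda$.

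\begin{lemma}\label{lem: sections}
Let $w$ be admissible, $x\in\partial w(y)$, and $E_h=E_h(y)$.
\begin{enumerate}[(a)]
\item $\partial w(y+\frac12E_h)\subset x+2hE_h^\circ$.
\item If $z\in y+\frac18E_h$, then $\frac14E_h\subset E_h(z)\subset4E_h$.
\item $|E_h|\ge c(n,\Lambda)h^{n/2}$.
\item If $\MA w(y+\frac12E_h)\ge\theta|E_h|$, then $|E_h|\le Ch^{n/2}$ and $(1+\gamma)E_h\subset E_{8h}$, where $C,\gamma>0$ depend only on $n$, $\Lambda$, and $\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $x=y=0$ and $w(0)=0$. Then $w$ and its Legendre transform $w^*$ are nonnegative and vanish at $0$, and $w\le h$ on $E_h$. If $z,e\in\frac12E_h$, then $w(z\pm e)-w(z)\le h$. This gives (a) and the first inclusion in (b). Exchanging $y$ and $z$ gives the second.

Let $U:=\{w^*\le h\}$. If $e\in E_h$, then $|e\cdot p|\le2h$ for $p\in U$. Conversely, if $|e\cdot p|\le h$ on $U$, then $w(\pm e)\le h$, so $e\in2E_h$. Since $0\in U$, the sets $U$ and $\conv(U\cup-U)$ have comparable volumes. Hence
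\begin{equation}\label{eqn: polar}
c_nh^n\le|E_h||U|\le C_nh^n.
\end{equation}
In the interior of $\dom(w^*)$ we have $A\subset\partial w(\partial w^*(A))$, so $\MA w^*\ge1/\Lambda$ there. Now \eqref{eqn: volume} bounds $|U|$ and gives (c).

In (d), the volume bound follows from (a). Thus $|U|\ge ch^{n/2}$. Let $e\in E_h$ and $V:=\{p:w^*(p)-e\cdot p\le3h\}\supset U$. Since $w^*(p)-e\cdot p\ge-h$, \eqref{eqn: volume} gives $|V|\le Ch^{n/2}$. So by \eqref{eqn: cone}, $\gamma\,e\cdot p\le3h$ on $V$ for some $\gamma>0$. By convexity along rays, $\gamma\,e\cdot p\le w^*(p)-e\cdot p$ outside $V$. Therefore $w((1+\gamma)e)\le4h$, and the same holds for $-e$.
\end{proof}

If the hypothesis of (d) holds at all heights up to $h$, iteration gives $\alpha>0$ with
\begin{equation}\label{eqn: decay}
E_{\tau h}\subset C\tau^\alpha E_h\quad\text{for}\quad0<\tau\le1.
\end{equation}
In particular, $w$ is then not affine on any segment centered at $y$. This applies whenever $\MA w\ge\lambda>0$ on a half-ball centered at $y$.

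\begin{lemma}\label{lem: half ball}
Let $w:\R^n\to\R$ be convex with no line in its graph. Let $B$ be a ball centered at $0$ and $B^+$ an open half of it. Suppose $\MA w\ge\lambda$ on $y+B^+$ and $|E_h(y)|\ge\lambda h^{n/2}$ for all $h$. Then $w$ is differentiable at $y$. Moreover, if $E_h(y)\subset B$ and $e\in\overline{B^+}$, then
\[
w(y+e)-w(y)-\nabla w(y)\cdot e\le h\quad\text{implies}\quad e\in C(n,\lambda)E_h(y).
\]
\end{lemma}

\begin{proof}
Assume $y=0$ and $w(0)=0$. If $\partial w(0)$ is not a point, choose $e\in B^+$ such that $e\cdot x$ is not constant on it. Let $\hat x$ and $\check x$ be a maximizer and a minimizer, and set $\xi:=\hat x-\check x$. Then $\xi\cdot e>0$ and $E_h\subset\{|\xi\cdot z|\le h\}$. After subtracting $\hat x\cdot z$, we have $w\ge0$ and $w(te)=o(t)$ as $t\downarrow0$. So, for small $h$, the convex set $\{w\le h\}\cap B^+$ contains a point $t_hhe$ with $t_h\to\infty$. It also contains $E_h\cap B^+$, which has volume at least $ch^{n/2}$. This contradicts \eqref{eqn: volume} and \eqref{eqn: cone}.

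For the second assertion, apply \eqref{eqn: volume} and \eqref{eqn: cone} to $\conv((E_h\cap B^+)\cup\{e\})$, with $\xi\in E_h^\circ$ chosen to maximize $\xi\cdot e$.
\end{proof}

\subsection*{Part 3: Localization and blow-ups}
If $X$ is convex, let $D:=\overline X$. Otherwise, let $D\subset X$ be a closed ball centered at $\bar x$. Define the Lipschitz convex function
\[
v(y):=\max_{x\in D}\{x\cdot y-u(x)\}.
\]
For $x\in\interior D$, we have $y\in\partial u(x)$ if and only if $x\in\partial v(y)$. Hence $\int_{\partial v(A)}f\le\int_{A\cap Y}g$ for Borel sets $A$. Let $\mathcal O:=\R^n$ if $X$ is convex, and let $\mathcal O$ be the open set $\{y:\partial v(y)\subset\interior D\}$ otherwise. If $y\in\mathcal O$, then every point of $X$ that maximizes the concave function $x\cdot y-u(x)$ lies in $D$. So equality holds for $A\subset\mathcal O$. Thus $v$ is admissible, and
\begin{equation}\label{eqn: MA}
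\MA v=\rho\le\Lambda\1_Y\quad\text{in }\R^n,\qquad\rho=\frac{g}{f(\nabla v)}\1_Y\quad\text{in }\mathcal O.
\end{equation}

\begin{lemma}\label{lem: C1}
If $n=2$, then $v\in C^1(\R^2)$. If $Y$ is concave at $\bar y$, then $v$ is differentiable at all points of $\partial Y$ near $\bar y$. In both cases, $\bar y\in\mathcal O$.
\end{lemma}

\begin{proof}
Let $n=2$, and suppose the closed convex set $K:=\{y:p,q\in\partial v(y)\}$ is nonempty for some $p\ne q$. For $y\in K$, the body $E_h(y)$ lies in a strip of width $Ch$ and has area at least $ch$. So $\bigcap_hE_h(y)$ contains some $e\ne0$, and then $y\pm e\in K$. Thus $K$ has no extreme point and contains a line. As $v$ is affine on $K$, this is impossible.

Now let $Y$ be concave at $\bar y$. Normalize so that $\bar x=\bar y=0$ and $u(0)=0$. Define $v_*$ like $v$, with $\overline{\conv(X)}$ in place of $D$. Then $\MA v_*\ge c\1_Y$. If $\lambda\conv(X)\subset D$, then $0\le\lambda v_*\le v\le v_*$, because $u(\lambda x)\le\lambda u(x)$. So $E_h^{v_*}(0)\supset E^v_{\lambda h}(0)$, and Lemma~\ref{lem: half ball} shows that $v_*$, hence $v$, is differentiable at $\bar y$.

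In both cases $\partial v(\bar y)=\{\bar x\}$, so $\bar y\in\mathcal O$. In the concave case, Lemma~\ref{lem: half ball} now applies to $v$ itself at nearby points of $\partial Y$.
\end{proof}

From now on, we assume that $Y$ is concave at $\bar y$, or that $n=2$ and $\partial Y$ is smooth. Choose coordinates and $r_0>0$ such that $\bar y=0$, $B_{4r_0}\subset\mathcal O$, and
\[
Y\cap B_{4r_0}=\{P>0\}\cap B_{4r_0}\quad\text{with}\quad P(y):=y_n-\psi(y'),\quad\psi\in C_c^\infty(\R^{n-1}).
\]
We may assume that $v$ is differentiable on $\partial Y\cap B_{4r_0}$. Set $\Gamma:=\partial Y\cap\overline B_{2r_0}$ and $\Gamma':=\partial Y\cap B_{3r_0/2}$. Sections refer to $v$ unless we say otherwise. Constants may depend on $v$ and on this chart, but not on base points or heights.

A compact set $G\subset\Gamma$ is {\it thick} if $|Y\cap(y+E)|\ge\frac18|E|$ for all $y\in G$ and all symmetric convex $E\subset B_{r_0}$. Since the bodies $E_1(y)$, $y\in\Gamma$, are uniformly bounded, Lemma~\ref{lem: sections}(d) and \eqref{eqn: decay} then hold uniformly for $y\in G$ and $h\le1$. The rest of this section proves the following statement.

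\begin{proposition}\label{prop: local}
Suppose that one of the following holds:
\begin{enumerate}[(I)]
\item $P$ is convex in $B_{4r_0}$ and $G=\Gamma$;
\item $n=2$, $G$ is thick, and $P$ is convex near each point of $G\setminus\{0\}$.
\end{enumerate}
Then $\interior D\cap\nabla v(G\cap\overline B_{r_0})$ is tame.
\end{proposition}

In (I), the set $G$ is thick, since $Y$ contains a half-ball at each of its points. The proposition then says that $(\bar x,\bar y)$ is good. Together with Lemma~\ref{lem: convex}, this proves Theorem~\ref{thm: all n}.

Fix an integer $m\ge3$, on which constants may depend. When a thick set is given, we take $m>1/\alpha$, with $\alpha$ as in \eqref{eqn: decay}. For $y\in\Gamma$ and $E=E_h(y)$, define the following functions of $(y,h)$:
\begin{gather*}
a:=\max_{e\in E}|e|,\qquad b:=\max\{t:t\e_n\in E\},\qquad\omega:=ah^{(n-2)/2},\\
L:=\max_{e\in E}|\nabla P(y)\cdot e|,\qquad N:=a^m+\max_{2\le k<m}\,\max_{e\in E}|D^kP(y)[e,\dots,e]|.
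\end{gather*}
Since $v$ is Lipschitz, $E\supset B_{ch}$, and so $L\ge b\ge ch$. By Taylor's formula,
\begin{equation}\label{eqn: Taylor}
|P(y+te)-t\nabla P(y)\cdot e|\le Ct^2N\quad\text{for}\quad e\in E,\ |t|\le1.
\end{equation}
We measure the {\it flatness} and the {\it steepness} of $\partial Y$ in the section by
\[
F:=\frac NL\quad\text{and}\quad S:=\frac{L+N}{b}.
\]
Replacing $h$ by $\tau h$, with $\tau\le1$, increases each of them by at most a factor $1/\tau$. If $F$ is small, then so is $a$, since $a^m\le CFa$. By \eqref{eqn: Taylor}, $Y$ then fills at least a quarter of $y+\frac12E$, and Lemma~\ref{lem: sections}(d) applies.

By John's lemma, there is a matrix $T$ with $TB_1\subset E\subset\sqrt n\,T\overline B_1$. The {\it rescalings} of $v$ and $P$ at $(y,h)$ are
\[
\frac{v(y+Tz)-v(y)-\nabla v(y)\cdot Tz}{h}\quad\text{and}\quad\frac{P(y+Tz)}{L+N}.
\]
Slopes of the rescaling of $v$ correspond to slopes of $v$ through the map
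\begin{equation}\label{eqn: back}
p\mapsto\nabla v(y)+hT^{-t}p.
\end{equation}
The product of the $n-1$ largest singular values of $hT^{-t}$ is $h^{n-1}\|T\|/|\det T|\le C\omega$, by Lemma~\ref{lem: sections}(c). So \eqref{eqn: back} multiplies $\HH^{n-1}$, and the Hausdorff content $\HH^{n-1}_\infty$, by at most $C\omega$.

\begin{lemma}\label{lem: blow up}
Let $y_j\in\Gamma$. Suppose that $F(y_j,h_j)\to0$, or that $h_j\to0$ and the $y_j$ lie in the thick set $G$. Along a subsequence, the rescalings $(w_j,P_j)$ at $(y_j,h_j)$ converge in $C^0_{\rm loc}\times C^m_{\rm loc}$ to a pair $(w,Q)$. Here $Q$ is a nonzero polynomial with $Q(0)=0$, which is linear in the first case. The function $w$ is admissible, $0=w(0)\le w\le C_R$ in $B_R$ for each $R$, and
\[
\MA w=\kappa\1_{\{Q>0\}}\quad\text{with}\quad c\le\kappa\le C.
\]
Moreover, $E^{w_j}_\tau(z_j)\to E^w_\tau(z)$ whenever $z_j\to z$ and $\tau>0$.
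\end{lemma}

\begin{proof}
In both cases $a\to0$ and $a^m/L\to0$. In the second, this is because $a\le Ch^\alpha$ and $L\ge ch$. So $D^mP_j\to0$ uniformly, while the lower order Taylor polynomial of $P_j$ at $0$ has norm comparable to one. This gives $Q$. For each fixed $t\ge1$, Lemma~\ref{lem: sections}(d) applies at $(y_j,th_j)$ for large $j$, with uniform constants. This bounds $w_j$ locally, and it shows that $|\det T_j|^2h_j^{-n}$ is comparable to one. The equation follows from \eqref{eqn: MA}, as $f$ and $g$ are continuous and $\partial v$ is continuous at points of $\Gamma$. Finally, sublevel sets of convex functions converge at levels above the minimum. In particular, $E^w_1(0)$ is bounded, so the graph of $w$ contains no line.
\end{proof}

\subsection*{Part 4: Flat sections produce large jumps}
No thick set is needed in this part.

\begin{lemma}\label{lem: half space}
Let $H$ be an open half-space with $0\in\partial H$. Let $w\ge w(0)=0$ be admissible, with $\MA w=\kappa\1_H$ and $\kappa>0$. Then $w>0$ on $\overline H\setminus\{0\}$. For every $\epsilon>0$ and all small $\tau$,
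\[
B_{\tau^{1/2+\epsilon}}\subset E^w_\tau(0)\subset B_{\tau^{1/2-\epsilon}}.
\]
\end{lemma}

\begin{proof}
Lemma~\ref{lem: sections}(d) applies at every point of $\overline H$ and every height. So $w$ is strictly convex, hence smooth, in $H$. By Lemma~\ref{lem: half ball}, the sets $W_\tau:=\{w\le\tau\}\cap\overline H$ satisfy
\begin{equation}\label{eqn: W}
E^w_\tau(0)\cap\overline H\subset W_\tau\subset CE^w_\tau(0).
\end{equation}
This gives the first assertion. Write $x=\nabla w(z)$, $A=D^2w(z)$, and $\varphi=x\cdot z\ge w$, and set
\[
\zeta_w(s):=s^{n/2}\int_He^{-s\varphi}\,\d z.
\]
This function is bounded, since $|W_\tau|\le C\tau^{n/2}$.

For any nonnegative nondecreasing function $k$ on $(0,R)$, with almost everywhere derivative $k'$, we have $\int_0^R(n-srk')e^{-sk}r^{n-1}\,\d r\ge0$. Apply this to $\varphi$ along the rays from $0$ in $H$. Apply it also to $\varphi=x\cdot\nabla w^*(x)$ along the rays from $0$ in the convex set $\dom(w^*)$, in which $\nabla w(H)$ has full measure. As $\nabla w$ has constant Jacobian in $H$, we obtain
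\[
\int_H(n-s\varphi-sAz\cdot z)e^{-s\varphi}\,\d z\ge0\quad\text{and}\quad\int_H(n-s\varphi-sA^{-1}x\cdot x)e^{-s\varphi}\,\d z\ge0.
\]
Their sum is the monotonicity formula
\[
\zeta_w'(s)\ge\frac{s^{n/2}}4\int_H|A^{1/2}z-A^{-1/2}x|^2e^{-s\varphi}\,\d z.
\]
So $\zeta_w$ has a finite limit at infinity.

Let $\tau_j\to0$, and let $w_j:=w(T_j\,\cdot\,)/\tau_j$ be rescalings of $w$ at $(0,\tau_j)$, rotated so that $T_jH=H$. As in Lemma~\ref{lem: blow up}, a subsequence converges to a function $\bar w$ satisfying the hypotheses of the present lemma. By \eqref{eqn: W}, $w_j\ge c|z|-1$ in $H$, so $\zeta_{w_j}\to\zeta_{\bar w}$. Since $\zeta_{w_j}(s)=\tau_j^{n/2}|\det T_j|^{-1}\zeta_w(s/\tau_j)$, the function $\zeta_{\bar w}$ is constant. Hence $D^2\bar w\,z=\nabla\bar w$ in $H$, and $\bar w$ is $2$-homogeneous on $\overline H$. As the sequence was arbitrary, for every $\delta>0$ and all small $\tau$ we have
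\[
(1-\delta)W_\tau\subset2W_{\tau/4}\subset(1+\delta)W_\tau.
\]
Iterating and using \eqref{eqn: W} concludes the proof.
\end{proof}

\begin{lemma}\label{lem: flat}
There is $\epsilon_1>0$ with the following property. If $y\in\Gamma$, $F(y,h)\le\epsilon_1$, and $x:=\nabla v(y)\in\interior D$, then $\partial u(x)\not\subset y+\frac12E_h(y)$.
\end{lemma}

\begin{proof}
We first claim that, for suitable $\epsilon_1,\tau_0>0$, the bound $F(y,h)\le\epsilon_1$ implies $F(y,\tau h)\le F(y,h)$ for some $\tau\in[\tau_0,\frac12]$. If not, blow up along a sequence of counterexamples with $\epsilon_1=\tau_0=1/j$. By Lemma~\ref{lem: half space}, there are $\tau\le\frac12$ and $r,R\in(0,1)$ with $R^2\le r$ such that $rE_{h_j}\subset E_{\tau h_j}\subset RE_{h_j}$ for large $j$. Then $F(y_j,\tau h_j)\le(R^2/r)F(y_j,h_j)$, a contradiction. Iterating the claim gives
\begin{equation}\label{eqn: persists}
F(y,t)\le C\epsilon_1\quad\text{for all}\quad t\le h,
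\end{equation}
where $C$ does not change when $\epsilon_1$ is decreased. In particular, $E_t(y)$ shrinks to $\{0\}$.

Translate so that $x=y=0$ and $v(0)=0$. If $\epsilon_1$ is small, there is a uniform $c_1>0$ such that
\begin{equation}\label{eqn: growth}
v(e)\ge c_1t\quad\text{for}\quad e\in\overline Y\cap\partial E_t,\ t\le h.
\end{equation}
Indeed, otherwise a blow-up would vanish at a point of $\overline H\setminus\{0\}$.

Suppose that $\partial u(0)\subset\frac12E_h$. For small $t_0$, pick $e_0\in E_{t_0}$ with $\nabla P(0)\cdot e_0=-L(t_0)$, and pick $x'\in\partial v(e_0)$. Then $x'$ is close to $0$. So $x'\in\interior D$ and $e_0\in\partial u(x')\subset E_h$. Write $e_0=\sum_{i\ge1}\lambda_ie_i$ as a convex combination of points $e_i\in\overline Y\cap\partial u(x')$, and let $t_i:=v(e_i)+v(-e_i)\le h$. Since $v$ is affine on $\partial u(x')$, \eqref{eqn: growth} gives $c_1\sum\lambda_it_i\le v(e_0)\le t_0$. By \eqref{eqn: Taylor} and \eqref{eqn: persists}, for $e_i\ne0$,
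\[
-\nabla P(0)\cdot e_i\le CN(t_i)\le C\epsilon_1L(t_i)\le C\epsilon_1(1+t_i/t_0)L(t_0).
\]
Averaging gives $1\le C\epsilon_1(1+1/c_1)$, which is false for small $\epsilon_1$.
\end{proof}

If $y\in\Gamma'$ and $F(y,h)$ is small, then Taylor's formula and Lemma~\ref{lem: sections}(b) give
\begin{equation}\label{eqn: neighbors}
F(\tilde y,h)\le C_1F(y,h)\quad\text{for all}\quad\tilde y\in\partial Y\cap(y+\tfrac18E_h(y)).
\end{equation}
Fix $\epsilon_0\le\epsilon_1/C_1$ such that \eqref{eqn: neighbors} holds whenever $F(y,h)\le\epsilon_0$, and set
\[
\Sigma(y,h):=\nabla v\big(\partial Y\cap(y+\tfrac18E_h(y))\big).
\]

\begin{lemma}\label{lem: cell}
If $y\in\Gamma'$ and $F(y,h)\le\epsilon_0$, then $\interior D\cap\Sigma(y,h)$ is contained in $J$ and has $\HH^{n-1}$ measure at most $C\omega(y,h)$.
\end{lemma}

\begin{proof}
Lemma~\ref{lem: flat} applies at each $\tilde y$ in \eqref{eqn: neighbors}, which gives the inclusion. Let $w$ be the rescaling of $v$ at $(y,h)$, and let $\hat u(p):=\max_{|z|\le2\sqrt n}\{p\cdot z-w(z)\}$. Suppose \eqref{eqn: back} sends $p$ into our set. Then $|p|\le2$ by Lemma~\ref{lem: sections}(a). By Lemmas~\ref{lem: flat} and \ref{lem: sections}(b), $\partial\hat u(p)$ contains a segment of length $\frac18$. Now apply \eqref{eqn: jumps} to $\hat u$.
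\end{proof}

\subsection*{Part 5: Sections do not become steep before they become flat}
From here on, $G$ is as in Proposition~\ref{prop: local}.

\begin{lemma}\label{lem: Pogorelov}
There is $c_0>0$ such that every $\sigma\in(0,1)$ admits $\delta>0$ with the following property. If $y\in G$, $h\le\delta$, $e\in E_h(y)$, and $|\partial_eP|\le\delta(L+N)$ on $y+E_h(y)$, then $c_0\sqrt\sigma\,e\in E_{\sigma h}(y)$.
\end{lemma}

\begin{proof}
Let $(w,Q)$ be a limit as in Lemma~\ref{lem: blow up} with $\partial_1Q\equiv0$. By compactness and a rotation, it suffices to show that $w(t\e_1)+w(-t\e_1)\le Ct^2$ for $|t|\le c$, with uniform constants.

By \eqref{eqn: polar}, the set $\{w^*\le1\}\subset\overline B_2$ contains a ball $B_c(p)$. Let $\tilde w:=w-p\cdot z-1$. Then $\Omega:=\{\tilde w<0\}\subset B_C$, $|\nabla\tilde w|\le C$ in $\Omega$, and $\tilde w\le-\frac34$ in a ball $B_c$. Approximate $\Omega$ by smooth uniformly convex domains. Approximate $\MA w$ by uniformly bounded, smooth, positive functions independent of $z_1$. The corresponding solutions $w_k$ with zero boundary values are smooth and converge uniformly to $\tilde w$. For large $k$, the function $\phi:=w_k+\frac12$ satisfies $|\nabla\phi|\le C$ in $\{\phi<0\}$.

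Consider a maximum point of $\log|\phi|+\log\phi_{11}+\frac12\phi_1^2$ in $\{\phi<0\}$. Diagonalize $D^2\phi$ there by a linear map that preserves $\partial_1$. Pogorelov's computation differentiates the equation only in $z_1$, so no derivative of the right-hand side appears. It yields
\[
0\ge\frac n\phi-\frac{\phi_1^2}{\phi^2\phi_{11}}+\phi_{11}.
\]
Hence $|\phi|\phi_{11}\le C$ in $\{\phi<0\}$, and $\phi_{11}\le C$ in $B_c$. Now let $k\to\infty$.
\end{proof}

\begin{lemma}\label{lem: steep}
There are $S_0,\tau_1,h_0>0$ with the following property. If $y\in G$, $h\le h_0$, and $S(y,h)\ge S_0$, then for some $\tau\in[\tau_1,\frac12]$, either $F(y,\tau h)<\epsilon_0$ or $S(y,\tau h)\le S(y,h)$.
\end{lemma}

\begin{proof}
Otherwise, there are $y_j\in G$ and $h_j\to0$ with $S(y_j,h_j)\to\infty$ for which both alternatives fail for all $\tau\in[\frac1j,\frac12]$. Pass to a limit $(w,Q)$, and let $r(\tau)$ and $R(\tau)$ be the inradius and the circumradius of $E^w_\tau(0)$. Below, $\tau\le\frac12$ is fixed, $j$ is large depending on $\tau$, and we omit $y_j$ from the notation.

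Since $\partial_nP=1$ and $S(h_j)\to\infty$, Lemma~\ref{lem: Pogorelov} applies to $e=b(h_j)\e_n$. It gives $b(\tau h_j)\ge c_0\sqrt\tau\,b(h_j)$. As the second alternative fails,
\begin{equation}\label{eqn: amplitude}
(L+N)(\tau h_j)\ge c_0\sqrt\tau\,(L+N)(h_j).
\end{equation}
As the first fails, $N(\tau h_j)\ge c\sqrt\tau\,(L+N)(h_j)$. But $N$ involves only terms of order at least two, so in the limit
\begin{equation}\label{eqn: long}
R(\tau)^2\ge c\sqrt\tau.
\end{equation}

Let $\beta:=1/(8n)$. Fix $\sigma\le\frac12$ with $\sigma^\beta\le c_0$, and take $\delta$ from Lemma~\ref{lem: Pogorelov}. On $y_j+E_{h_j}$ we have $|\partial_{T_je}P|\le C|e|(L+N)(h_j)$ for every $e$. So by \eqref{eqn: amplitude}, there is $c_2>0$ such that, if $r(\tau)\le c_2\sqrt\tau$, then Lemma~\ref{lem: Pogorelov} applies at height $\tau h_j$ to each vector $T_je$ with $|e|<r(\tau)$. In that case $r(\sigma\tau)\ge\sigma^{1/2+\beta}r(\tau)$. In the opposite case, $r(\sigma\tau)\ge\sigma r(\tau)\ge\sigma c_2\sqrt\tau$. By induction, $r(\tau)\ge c\tau^{1/2+\beta}$ for $\tau=\sigma^k$. Since $|E^w_\tau(0)|\le C\tau^{n/2}$, for these $\tau$ we get
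\[
R(\tau)\le C\tau^{n/2}r(\tau)^{1-n}\le C\tau^{3/8}.
\]
This contradicts \eqref{eqn: long} as $k\to\infty$.
\end{proof}

Fix $h_0$ small. For $y\in G\cap\overline B_{r_0}$, define the stopping height
\[
h(y):=\sup\{h\le h_0:F(y,h)<\epsilon_0\},
\]
with $h(y):=0$ if there is no such $h$. Let $G_0:=\{h(y)=0\}$, a compact set. Let $E'_h(y)$ be the projection of $E_h(y)$ onto $\R^{n-1}$, and let $a_1$ be its circumradius. We claim that
\begin{equation}\label{eqn: before}
S(y,h)\le C\quad\text{and}\quad a(y,h)\le Ca_1(y,h)\quad\text{if}\quad h(y)\le h\le h_0,\ h>0.
\end{equation}
Both bounds are clear at $h=h_0$. To prove the first, descend from $h_0$ in steps. Halve the height when $S<S_0$, and use Lemma~\ref{lem: steep} otherwise. At each height above $h(y)$ reached in this way, $S\le\max\{S(y,h_0),2S_0\}$, and consecutive heights are comparable. For the second, we may assume $h(y)<h_0$, so that $F(y,h)\ge\epsilon_0$. Then $a\le Ca_1+L\le Ca_1+Ca^2/\epsilon_0$, and $a$ is small.

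\subsection*{Part 6: Summing over the stopped sections}
Let $\Psi(y'):=(y',\psi(y'))$ and $\Phi(y'):=v(\Psi(y'))+A|y'|^2$. Given $z=\Psi(z')$, $x\in\partial v(z)$, and $e'\in\R^{n-1}$, let $\tilde e:=(e',\nabla\psi(z')\cdot e')$. Since $v$ is Lipschitz and $|\Psi(z'+e')-z-\tilde e|\le C|e'|^2$, for large $A$ we have
\begin{equation}\label{eqn: Phi}
\Phi(z'+e')-\Phi(z')-p\cdot e'\ge\big[v(z+\tilde e)-v(z)-x\cdot\tilde e\big]+|e'|^2,
\end{equation}
where $p\cdot e':=x\cdot\tilde e+2Az'\cdot e'$. So $\Phi$ is uniformly convex. Let $\mm:=\Psi_\#(\MA\Phi)$, a locally finite measure on the graph of $\psi$.

Set $\eta:=1/300$. Choose a longest vector in $E'_h(y)$, and let $a_2$ be the greatest length of a vector in $E_h'(y)$ orthogonal to it. If $n=2$, then $a_2=0$.

\begin{lemma}\label{lem: measure}
If $y\in\Gamma'$, $h\le h_0$, and $S(y,h)\le\bar S$, then
\[
\mm(y+\eta E_h(y))\ge c(\bar S)\,a_1h^{(n-2)/2}\big(1+a_2h^{-1/2}\big).
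\]
\end{lemma}

\begin{proof}
For $e\in E_h(y)$ and $\lambda\le1$, \eqref{eqn: Taylor} gives $|P(y+\lambda e)|\le C\lambda\bar Sb$. Hence, for some $\lambda=\lambda(\bar S)>0$,
\[
\Psi(y'+\lambda E'_h(y))\subset y+\tfrac\eta2E_h(y).
\]
If $n=2$, we are done, since $\MA\Phi\ge1$. Otherwise we are in case (I).

Take $z'\in y'+\lambda E'_h(y)$ and $t:=\delta h$, with $\delta$ small. Let $U$ be the set of $e'$ for which the left side of \eqref{eqn: Phi} is at most $t$. Then $U\subset\overline B_{\sqrt t}$, so $\partial\Phi(z'+U)\supset B_{\sqrt t}(p)$ and $\MA\Phi(z'+U)\ge ct^{(n-1)/2}$. For $e'\in U$, Lemma~\ref{lem: half ball} gives $\tilde e\in CE_t(z)$. Since $E_t(z)\supset B_{ct}$, \eqref{eqn: decay} and Lemma~\ref{lem: sections}(b) yield
\[
\Psi(z'+U)\subset z+CE_t(z)\subset z+C\delta^\alpha E_h(y)\subset y+\eta E_h(y)
\]
for a fixed small $\delta$. Finally, $y'+\lambda E'_h(y)$ contains at least $c(1+a_1h^{-1/2})(1+a_2h^{-1/2})$ points $z'$ at mutual distances at least $3\sqrt t$. The corresponding sets $z'+U$ are disjoint.
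\end{proof}

Consider the sets $y+\eta E_{h(y)}(y)$ with $h(y)>0$. Going through the dyadic ranges of $h(y)$ in decreasing order, select a maximal disjoint subfamily, with centers $y_i$ and heights $h_i$. The set of any $y$ meets that of some $y_i$ with $h(y)\le2h_i$, say at $z$. By Lemma~\ref{lem: sections}(b),
\begin{equation}\label{eqn: Vitali}
E_{h(y)}(y)\subset8E_{h_i}(z)\subset32E_{h_i}(y_i),\quad\text{so}\quad y\in y_i+\tfrac18E_{h_i}(y_i).
\end{equation}
By continuity, $F(y_i,h_i)\le\epsilon_0$. So Lemma~\ref{lem: cell} shows that $\interior D\cap\nabla v(\{h(y)>0\})$ lies in $J$. By the same lemma, \eqref{eqn: before}, and Lemma~\ref{lem: measure}, its $\HH^{n-1}$ measure is at most
\[
C\sum_i\omega(y_i,h_i)\le C\sum_i\mm(y_i+\eta E_{h_i}(y_i))\le C\mm(B_{4r_0})<\infty.
\]

\subsection*{Part 7: The points that never stop}
It remains to prove that $\HH^{n-1}(\nabla v(G_0))=0$. We start with a rigidity statement. Write $z=(z_1,z'',z_n)$, where $z''$ is absent if $n=2$.

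\begin{lemma}\label{lem: rigidity}
Let $q$ be a concave polynomial of degree at least two, and let $Q(z):=z_n-q(z_1)$. Let $w$ be admissible, with $\MA w=\kappa\1_{\{Q>0\}}$ and $\kappa>0$. Suppose that, for each $z\in\{Q=0\}$ and all small $\tau$,
\begin{equation}\label{eqn: never flat}
\max_{e\in E^w_\tau(z)}|\nabla Q(z)\cdot e|\le C_z\max_{e\in E^w_\tau(z)}e_1^2.
\end{equation}
Then $w$ is differentiable on $\{Q=0\}$, and $\HH^{n-1}(\nabla w(\{Q=0\}))=0$.
\end{lemma}

\begin{proof}
By Part 2, at each point of $\{Q\ge0\}$ the function $w$ is differentiable and its sections shrink to $\{0\}$. Fix a value $x''$ taken by $\nabla_{z''}w$ on $\{Q=0\}$. Then $w-x''\cdot z''$ has a strict minimum on one of the planes where $(z_1,z_n)$ is constant. So it grows linearly on all of them, and
\[
\hat w(s,t):=\min_{z''}\{w(s,z'',t)-x''\cdot z''\}
\]
is a finite convex function. It is differentiable on the curve $t=q(s)$. Let $\pi(s):=\partial_t\hat w(s,q(s))$ and $\varphi(s):=\hat w(s,q(s))$. We will show that $\hat w$ is affine on $V:=\{t<q(s)\}$.

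Fix $s$, and let $z=(s,z'',q(s))$ attain the minimum. Let $e\in E^w_\tau(z)$ maximize $e_1$, and call this maximum $d$. Differentiability at $z$ implies that the left side of \eqref{eqn: never flat}, divided by $\tau$, tends to infinity. So $\tau=o(d^2)$ and $|Q(z\pm e)|\le Cd^2$. Therefore, at the two points $z\pm e-Q(z\pm e)\e_n$ of $\{Q=0\}$, the function $w$ exceeds its tangent plane at $z$ by $o(d^2)$. It follows that
\begin{equation}\label{eqn: second}
\liminf_{d\to0}\frac{\varphi(s+d)+\varphi(s-d)-2\varphi(s)}{d^2}\le\pi(s)q''(s).
\end{equation}
Recall that a continuous function is concave if this lower limit is nowhere positive.

Let $\ell$ be a supporting affine function of $\hat w$ at a point of $V$, with slope $(x_1,x_n)$. The closed convex set $K:=\{z:w(z)-x''\cdot z''=\ell(z_1,z_n)\}$ meets $\{Q<0\}$. It lies in $\{Q\le0\}$, by strict convexity in $\{Q>0\}$. Its extreme points lie on $\{Q=0\}$, because in a ball where $\MA w=0$ the function $w$ is the convex envelope of its boundary values.

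If $K$ is unbounded, it has a recession direction $e\ne0$. Then $e_1=0$ and $e_n\le0$, and the growth in $z''$ forces $e_n<0$. Hence $x_n=\lim_{t\to-\infty}\hat w(s,t)/t$, a number independent of $s$ and $\ell$.

If $K$ is bounded, then $\hat w=\ell$ on a chord joining two points $(s_i,q(s_i))$ with $s_1<s_2$. The curve lies above the chord, so $\pi\ge x_n$ on $[s_1,s_2]$ by monotonicity. By \eqref{eqn: second}, the nonnegative function $\varphi(s)-\ell(s,q(s))$ is concave there. It vanishes with its derivative at $s_1$, so it vanishes on $[s_1,s_2]$. Different functions $\ell$ thus give disjoint intervals, and only countably many of them occur.

So the second coordinate takes countably many values on the connected set $\partial\hat w(V)$, and is a constant $x_n$. Then $\hat w=k(s)+x_nt$ on $\overline V$ with $k$ convex, and $\pi\equiv x_n$. By \eqref{eqn: second}, $k$ is also concave. Thus $\hat w$ is affine on $V$.

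Consequently, the coordinates $(x_1,x_n)$ of a point of $\nabla w(\{Q=0\})$ are determined by $x''$. They are fixed linear combinations of the values of $\hat w$ at three points of $V$. These values are concave functions of $x''$, finite near each $x''$ under consideration. So $\nabla w(\{Q=0\})$ lies in a locally Lipschitz graph over an open subset of $\R^{n-2}$.
\end{proof}

Let $Z$ be a compact subset of $G_0\setminus\{0\}$, so that $P$ is convex near each point of $Z$. We claim that for each $\epsilon>0$ there is $R$ such that, for $y\in Z$ and $h\le1/R$,
\begin{equation}\label{eqn: porous}
\HH^{n-1}_\infty(\Sigma(y,h))\le\epsilon\,\mm(y+\eta E_h(y))+R\,\mm\big((y+RE_h(y))\setminus Z\big).
\end{equation}
Suppose this fails at $(y_j,h_j)$ with $R=j$, and pass to a limit $(w,Q)$. Write $\omega_j:=\omega(y_j,h_j)$. By Lemma~\ref{lem: sections}(a), the left side of \eqref{eqn: porous} is at most $C\omega_j$. So \eqref{eqn: before} and Lemma~\ref{lem: measure} give
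\begin{equation}\label{eqn: three}
\begin{gathered}
\HH^{n-1}_\infty(\Sigma(y_j,h_j))\ge c\epsilon\omega_j,\qquad a_2(y_j,h_j)^2\le C\epsilon^{-2}h_j,\\
\mm\big((y_j+jE_{h_j}(y_j))\setminus Z\big)\le C\omega_j/j.
\end{gathered}
\end{equation}

We first identify $Q$. It is convex, and it is not linear because $F\ge\epsilon_0$. Since $S\le C$, its derivative along the limit $e_\infty$ of $T_j^{-1}(b\,\e_n)$ is a positive constant. Since $v$ is differentiable on the compact set $\Gamma$, we have $b/h\to\infty$ uniformly there. Hence $a_2^2=o(L)$. Also, $|D^2P[e,e]|\le Ca_2^2$ for all $e\in E_{h_j}(y_j)$ such that $e'$ is orthogonal to the chosen longest vector of $E'_{h_j}(y_j)$. In the limit, the nonnegative form $D^2Q$ vanishes on a fixed hyperplane containing $e_\infty$. So in suitable linear coordinates, $Q=z_n-q(z_1)$ as in Lemma~\ref{lem: rigidity}.

Next we check \eqref{eqn: never flat}. Fix $z\in\{Q=0\}$ and $\tau\le1$. Choose $z_j\to z$ with $\tilde y_j:=y_j+T_jz_j\in\partial Y$. The bodies $E_{\tau h_j}(\tilde y_j)$ and $E_{h_j}(y_j)$ are comparable, and $S(\tilde y_j,\tau h_j)$ is bounded, uniformly in $j$. By Lemma~\ref{lem: measure},
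\[
\mm(\tilde y_j+\eta E_{\tau h_j}(\tilde y_j))\ge c(z,\tau)\,\omega_j.
\]
By \eqref{eqn: three}, this set meets $Z$ for large $j$. Then \eqref{eqn: neighbors} gives $F(\tilde y_j,\tau h_j)\ge\epsilon_0/C_1$. Letting $j\to\infty$ yields \eqref{eqn: never flat}.

By Lemma~\ref{lem: rigidity}, the image under $\nabla w$ of any compact part of $\{Q=0\}$ is compact and $\HH^{n-1}$-null. For large $j$, the preimage of $\Sigma(y_j,h_j)$ under \eqref{eqn: back} lies in any given neighborhood of one such image. Hence $\HH^{n-1}_\infty(\Sigma(y_j,h_j))=o(\omega_j)$. This contradicts \eqref{eqn: three} and proves \eqref{eqn: porous}.

For small $h$, choose a maximal disjoint family of sets $y_i+\eta E_h(y_i)$ with $y_i\in Z$. As in \eqref{eqn: Vitali}, the sets $\Sigma(y_i,h)$ cover $\nabla v(Z)$. By \eqref{eqn: decay}, $RE_h(y_i)\subset\frac18E_{C_Rh}(y_i)$. So if $z\in y_i+RE_h(y_i)$, then $E_h(y_i)$ is comparable to $E_{C_Rh}(z)$. Comparing volumes, we see that this happens for at most $C'_R$ indices $i$. Summing \eqref{eqn: porous} gives
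\[
\HH^{n-1}_\infty(\nabla v(Z))\le\epsilon\,\mm(B_{4r_0})+RC'_R\,\mm\big(\{0<\dist(\,\cdot\,,Z)\le CRh^\alpha\}\big).
\]
Let $h\to0$ and then $\epsilon\to0$. Exhausting $G_0\setminus\{0\}$ by compact sets shows that $\nabla v(G_0)$ is $\HH^{n-1}$-null. This proves Proposition~\ref{prop: local} and Theorem~\ref{thm: all n}.\qed

\section{Proof of Theorem~\ref{thm: plane}}\label{sec: plane}

We keep the notation of Section~\ref{sec: all n}, with $\psi(0)=\psi'(0)=0$, and show that $(\bar x,\bar y)$ is good. There are three cases.

\subsection*{Case 1: $\psi''$ has finite even order at $0$}
This includes the case $\psi''(0)\ne0$. Here $Y$ is convex or concave at $0$, and Section~\ref{sec: all n} applies.

\subsection*{Case 2: $\psi''$ has odd order at $0$}
After a reflection and a reduction of $r_0$, we have $\psi''(s)=s^k\kappa(s)$ in the chart, with $k$ odd and $0<\max\kappa\le2\min\kappa$. We claim that the concave side $G:=\Gamma\cap\{y_1\le0\}$ is thick.

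Let $y\in G$ and $\chi(s):=\psi(y_1+s)-\psi(y_1)-\psi'(y_1)s$. For $0\le s\le r_0$, we have $\psi''(y_1+s/2)\le-2\psi''(y_1-s)$. Integrating twice gives $\chi(s/2)\le-\frac12\chi(-s)$. So for every $e\in B_{r_0}$ with $e_1>0$, either $y-e\in Y$ or $y+e/2\in\overline Y$. This proves the claim. By Proposition~\ref{prop: local}, the set $\Sigma':=\interior D\cap\nabla v(G\cap\overline B_{r_0})$ is tame.

Now let $(x,y)\in\mathcal G$ with $x\in\interior D$, $|y|<r_0/2$, and $y_1>0$. Since $Y$ is convex at $y$, Lemma~\ref{lem: convex} gives $x\in J$. By \eqref{eqn: jumps}, the points with $\diam\partial u(x)\ge r_0/2$ form a tame set. For any other such $x$, the set $\partial u(x)$ has two extreme points on $\partial Y\cap B_{r_0}$. The segment between them misses $Y$, so they cannot both lie on the strictly convex arc $\{y_1>0\}$. Hence $x\in\Sigma'$, and the pair is good.

\subsection*{Case 3: $\psi$ vanishes to infinite order at $0$}
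Now the curvature may change sign infinitely often. We will find a flat section at $0$ with the help of the following estimate.

\begin{lemma}\label{lem: Holder}
There is $\beta\in(0,\frac12]$ such that $E_h(0)\supset B_{ch^{1-\beta}}$ for all small $h$.
\end{lemma}

Assume this for the moment, and take $m>1/\beta$. Suppose $F(0,h)>\epsilon_0$ for all small $h$. Since $N=a^m$ and $L\ge ch$, the body $E_h(0)$ contains a vector $e$ of length $ch^{1/m}$. So it contains $E:=\conv(B_{ch^{1-\beta}}\cup\{\pm e\})$. On $E$ we have $|\psi(y_1)|\le C|y_1|^m\le Ch$. Thus the convex set $E\cap\{y_2>Ch\}$ lies in $Y$ and has area at least $ch^{1-\beta+1/m}$. As $v$ is within $h$ of an affine function on this set, \eqref{eqn: volume} is violated for small $h$. Therefore $F(0,h)\le\epsilon_0$ for some $h$, and the pair is good by Lemma~\ref{lem: cell}. This proves Theorem~\ref{thm: plane}, given the lemma.

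\begin{proof}[Proof of Lemma~\ref{lem: Holder}]
Translate so that $\bar x=0$ and $v\ge v(0)=0$. Recall that $v\in C^1(\R^2)$. The convex set $K:=\{v=0\}$ lies in $\mathcal O$. It misses $Y$, since $v$ is strictly convex in $Y\cap\mathcal O$.

{\it Step 1: Choice of a direction.}
Points of $K\cap\partial Y$ at which $Y$ is convex with nonzero curvature are isolated in $K\cap\partial Y$, so there are countably many. By Sard's theorem, almost every direction is therefore tangent to $\partial Y$ at a point of $K$ only if $Y$ is concave there. Choose such a direction for which, in addition, the orthogonal line through $0$ meets $\interior D$. These directions have positive measure. Use orthonormal coordinates $y=(s,t)$ in which the chosen direction is vertical. It suffices to prove that
\begin{equation}\label{eqn: directional}
v(0,t)\le C|t|^{1+1/k}\quad\text{for some $k\ge1$ and all small $t$,}
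\end{equation}
since two independent directions then give the lemma by convexity.

Let $\overline Y\subset B_R$. As $\min_Dx_2<0<\max_Dx_2$, there are $M,r_1>0$ such that $|s|\le R+1$ and $|v_t(s,t)|\le r_1$ imply $|t|\le M$. By the choice of direction and compactness, there are $\theta,\delta>0$ such that the set
\[
\mathcal U:=\{|s|\le R+1,\ |t|\le M,\ v\le5\theta\}
\]
lies in $\mathcal O$ and has the following property:
\begin{equation}\label{eqn: segment}
\text{each point of $Y\cap\mathcal U$ is an endpoint of a vertical segment in $Y$ of length $\delta$.}
\end{equation}
Choose $\epsilon$ with $|\epsilon|R\le\theta$ and $(\epsilon,0)\in\interior D$. Decrease $r_1\le1$ so that $2Mr_1\le\theta$ and $\{\epsilon\}\times[-r_1,r_1]\subset\interior D$.

{\it Step 2: An auxiliary function.}
Let $\phi(\xi):=c\,\xi_+^4(1-\xi)_+^4$, with $\int\phi=1$. For $p_-\le0\le p_+$ with $r:=p_+-p_-\in(0,r_1]$, put $\xi(s,t):=(v_t(s,t)-p_-)/r$, which is nondecreasing in $t$. Define
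\[
I(s):=\int_\R\phi(\xi(s,t))\,\d t,\qquad W(s):=\int_0^1\phi(\lambda)\min_t\{v(s,t)-\epsilon s-(p_-+r\lambda)t\}\,\d\lambda.
\]
Both are continuous in $(s,p_\pm)$, and $I>0$. With $\rho$ as in \eqref{eqn: MA},
\begin{equation}\label{eqn: identities}
I''=-\frac1{r^2}\int\phi''(\xi)\rho\,\d t\quad\text{and}\quad W''=\frac1r\int\phi(\xi)\rho\,\d t.
\end{equation}
For smooth uniformly convex $v$, the first identity is an integration by parts in $t$. The second holds because the minimum in $W$ has second derivative $\det D^2v/v_{tt}$ in $s$. Both pass to our $v\in C^1$ by approximation. So $I$ and $W$ are locally $C^{1,1}$ in $s$, and affine on each of the half-lines $|s|\ge R$. By the choice of $\epsilon$ and $r_1$, $W\to\infty$ as $|s|\to\infty$. For $|s|\le R$, the function $W$ is $M$-Lipschitz in each of $p_\pm$, and it differs from $\min_tv(s,t)-\epsilon s$ by at most $Mr$.

For a large $k$ to be chosen, set
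\[
\Theta(s,p_-,p_+):=Ar^{-k}I+W-Mr.
\]
Here $A\ge1$ is so large that $\Theta\ge\theta$ when $r=r_1$ and $|s|\le R$. We claim that $\Theta\ge\theta$ everywhere. At $s=0$, this gives $I(0)\ge cr^k$. Taking $(p_-,p_+)$ equal to $(0,r)$ and to $(-r,0)$, we find $|v_t(0,t)|\le r$ for $|t|\le cr^k$, which is \eqref{eqn: directional}.

{\it Step 3: Proof of the claim.}
If the claim fails, then for some $r_2>0$ the minimum of $\Theta$ over $r_2\le r\le r_1$ is less than $\theta$. Take minimizing values $p_\pm$, and for these the largest minimizing $\bar s$. Then $|\bar s|\le R$, $r<r_1$, and $\min_tv(\bar s,t)\le3\theta$. So for $s$ near $\bar s$, all points $(s,t)$ with $0\le\xi\le1$ lie in $\mathcal U$.

There are points $s$ arbitrarily close to $\bar s$ at which \eqref{eqn: identities} holds and $\partial_{ss}\Theta>0$. At such a point,
\[
\int(\phi''-\phi)(\xi)\,\rho\,\d t<0.
\]
Fix $\xi_0\in(0,\frac12)$ such that $\phi''-\phi\ge|\phi'|$ outside $[\xi_0,1-\xi_0]$. It follows that there is $(s,t_0)\in Y$ with $\xi(s,t_0)\in[\xi_0,1-\xi_0]$, and that
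\[
\int|\phi'(\xi)|\1_Y\,\d t\le CI(s).
\]
Here and below, $C$ is independent of $k$, $A$, and $r$.

Suppose the segment given by \eqref{eqn: segment} goes upward from $(s,t_0)$. For $t\ge t_0$, the function $(1-\xi)_+^3$ is nonincreasing, vanishes for $t>M$, and is at most $C(|\phi'|+\phi)(\xi)$. Hence
\[
\int_{t_0}^\infty(1-\xi)_+^3\,\d t\le C\int_{t_0}^{t_0+\delta}(1-\xi)_+^3\,\d t\le CI(s).
\]
Since $-\xi\phi'(\xi)\le C\phi(\xi)$ for $\xi\le1-\xi_0$, we conclude that
\[
r\,\partial_{p_+}I=-\int\xi\phi'(\xi)\,\d t\le CI.
\]
If the segment goes downward, the same argument gives $-r\,\partial_{p_-}I\le CI$. By continuity, one of these two inequalities holds at $\bar s$.

Now take $k>C$. Moving the corresponding endpoint $p_\pm$ slightly outward strictly decreases $r^{-k}I$ and does not increase $W-Mr$. This contradicts minimality.
\end{proof}

\section{Proof of Theorem~\ref{thm: SBV}}\label{sec: SBV}

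By \cite{FK} and \cite{DF1}, $u\in W^{2,1}_{\rm loc}(X\setminus\Sigma)$. Also, $\MA u\ge c>0$ in $X$. By Mooney's theorem \cite[Theorem 1.1]{Mo}, there is an $\HH^{n-1}$-null Borel set $\Sigma_0$ such that, at each point of $X\setminus\Sigma_0$, some supporting plane touches the graph of $u$ only at that point. The Cantor part of the derivative of a $BV$ map vanishes on sets of $\sigma$-finite $\HH^{n-1}$ measure (see \cite[Proposition 3.92]{AFP}), and so on $J\cup\Sigma_0$. It therefore suffices to show that $\Delta u(K)=0$ for each compact set $K\subset\Sigma\setminus(J\cup\Sigma_0)$.

On $K$, the map $y=\nabla u(x)$ is continuous and injective. We may assume that its image lies in one graph $\{y_n=\psi(y')\}$ with $\psi\in C^{1,1}$. Let $p(x):=x'+x_n\nabla\psi(y')$. For $x,\tilde x\in K$, monotonicity gives
\[
0\le(x-\tilde x)\cdot(y-\tilde y)\le(p-\tilde p)\cdot(y'-\tilde y')+C|y'-\tilde y'|^2.
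\]
So the map $\pi:=p+(C+1)y'$, from $K$ to $\R^{n-1}$, satisfies $|y'-\tilde y'|\le|\pi-\tilde\pi|$.

This has two consequences. First, $\pi$ determines $y$, and hence $x$. So the compact set $\{(\pi(x),x_n):x\in K\}\subset\R^n$ is a graph, and it has Lebesgue measure zero. Second, $y$ and $x'=\pi-(C+1)y'-x_n\nabla\psi(y')$ are Lipschitz functions of $(\pi,x_n)$ on this set. Therefore $\{x+\nabla u(x):x\in K\}$ has Lebesgue measure zero as well.

Finally, $\Delta u\le\MA(u+\frac12|x|^2)$ as measures. This follows by mollification from the inequality $\operatorname{tr}A\le\det(\mathrm{Id}+A)$ for $A\ge0$. Thus $\Delta u(K)=0$.\qed

\end{document}
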